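\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cW}{\mathcal W}
\newcommand{\nn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Mixing of the viscous and inviscid scalar conservation laws\\ with an arbitrarily degenerate noise}
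\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study scalar conservation laws on $\T^d$ with an additive noise that is white in time. For positive viscosity we prove that the invariant measure is unique and exponentially mixing, for every locally Lipschitz flux and with no condition on the directions of the noise. This removes the H\"ormander-type condition and the polynomial form of the flux from a theorem of Peng and Su, and adds a rate. For a polynomial flux and a smooth finite-dimensional noise, we show that the mixing is uniform in the viscosity if and only if the coefficients of the nonlinear terms span $\R^d$. In that case a logarithmic rate holds uniformly over all integrable initial data, and the inviscid equation has a unique invariant measure, whatever the degree of the flux.
\end{abstract}

\noindent\textbf{Keywords:} stochastic conservation laws, exponential mixing, inviscid limit, averaging lemma.

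\section{Introduction and Main results}

\subsection{Introduction}

This paper concerns the statistical equilibrium of the equation
\begin{equation}\label{eq}
\mathrm du_t+\dv A(u_t)\dd t=\nu\Delta u_t\dd t+\mathrm d\eta_t,\qquad x\in\T^d=\R^d/2\pi\Z^d,\quad u_t(x)\in\R .
\end{equation}
Here $A:\R\to\R^d$ is the flux, $\nu\ge0$ is the viscosity, and $\eta$ is a Wiener process which may act in a single direction, or vanish. The equation is a basic model in which a random force injects energy, the nonlinearity carries it to small scales, and viscosity or shocks remove it. We ask whether the transition semigroup $P_t$ has exactly one invariant measure, how fast this measure attracts, and whether the answers survive as $\nu\to0$.

The theory began with the Burgers equation, $d=1$ and $A(u)=u^2/2$. Sinai \cite{Sin} treated the viscous case, and E, Khanin, Mazel and Sinai \cite{EKMS} the inviscid one. For $d=1$ and a strongly convex flux, mixing rates independent of $\nu$ are found in Boritchev \cite{Bor} and, for the Burgers equation, in Boritchev and Kuksin \cite{BK}. In higher dimensions much is known for Hamilton--Jacobi equations \cite{DiS,IKZ}, but these are linked to \eqref{eq} only when $d=1$.

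For a general flux and $\nu=0$, the main reference is Debussche and Vovelle \cite{DV15}. Under a non-degeneracy condition on $A$, they obtain an invariant measure if $|A''(u)|\le C(1+|u|)$, and its uniqueness if $A''$ is bounded. Extensions are surveyed in \cite{CP}. Dirichlet conditions with a multiplicative noise are studied in \cite{DZZ}. For $\nu>0$, Martel and Reygner \cite{MR} prove uniqueness when $d=1$ and the flux grows polynomially. Djurdjevac and Rosati \cite{DR} prove geometric synchronization under Dirichlet conditions, using the loss of mass at the boundary. On the circle, Djurdjevac and Shirikyan \cite{DS23} prove exponential stability for bounded forces and almost sure convergence of trajectories for random forces. Gao and Li \cite{GL} have recently obtained polynomial mixing for a damped equation on the line.

The work closest to ours is that of Peng and Su \cite{PS}. They take $\nu>0$, any $d$, a polynomial flux, and a noise acting on a finite symmetric set $\mathcal Z_0$ of Fourier modes. From $\mathcal Z_0$ and the leading coefficient of $A$ they generate a set $\mathcal Z_\infty\supseteq\mathcal Z_0$. Their H\"ormander-type condition asks that every wave vector outside $\mathcal Z_\infty$ be orthogonal to all non-constant coefficients of $A$. Under this condition, or if $A$ is affine, they prove by Malliavin calculus that there is a unique invariant measure on $H^\nn$, $\nn=\lfloor d/2+1\rfloor$. They give no rate of convergence.

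Our approach uses no smoothing by the noise. For $\nu>0$ the difference of two solutions solves a Fokker--Planck equation, whose positivity makes the $L^1$ contraction strict as long as the solutions are bounded. This mechanism is known: see \cite{Sin,Shi,DS22,DS23}, and \cite{DR} for the combination of a strict contraction with a Lyapunov function. Three points need further work.
\begin{itemize}
\item[(1)] If the growth of $A$ is unrestricted, subtracting the noise from $u$ creates a source term that cannot be controlled. We bound $u$ instead by a stochastic Moser iteration, following \cite{DMS,DG}. The flux drops out of this iteration.
\item[(2)] The strict contraction degenerates as $\nu\to0$, so compactness must come from the flux. The averaging estimate of \cite{DV15} weights the entropy dissipation by $|A''|$, and this is the origin of the cubic restriction there. We cut the range of $u$ into dyadic bands, and in each band we measure translations by a linear map adapted to the flux at that amplitude. The constants then depend only on the dimension and the degree.
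\item[(3)] In each band we need an estimate that is linear in $\|u_0\|_{L^1}$ and independent of $\nu$. We get it by joining two points at the same time by a chain of characteristics, whose durations have both signs and are given by Lagrange interpolation.
\end{itemize}
The kinetic function used in (2) and (3) is that of \cite{LPT}. Arguments along trajectories have been used for kinetic equations in \cite{JV,GM}, and dispersive estimates for unbounded data on $\R^d$ are proved in \cite{SS}. Our last step is a quantitative form of the small-noise argument of \cite{DiS,Bor,DV15}.

\textbf{Thus exponential mixing at a fixed viscosity needs no non-degeneracy at all, while uniformity in the viscosity is decided by an algebraic condition on the flux alone.}

\subsection{Main results}

The torus carries the normalized Lebesgue measure, $\|\cdot\|_p$ is the $L^p$ norm, and $L^p_0$ is the subspace of functions with zero mean. Another value of the mean is reduced to this one by translating $A$. We always assume that $A$ is locally Lipschitz and that
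\begin{equation}\label{noise}
\eta_t=\sum_{j\ge1}\sigma_jW_j(t),\qquad \int_{\T^d}\sigma_j\dd x=0,\qquad \Sigma:=\sum_{j\ge1}\sigma_j^2,\qquad G^2:=\|\Sigma\|_\infty<\infty .
\end{equation}
The $W_j$ are independent Brownian motions for a filtration $(\mathcal F_t)$ satisfying the usual conditions. We speak of the \emph{polynomial setting} when
\[
A(u)=\sum_{j=0}^{\Bbbk}c_ju^j,\quad c_j\in\R^d,\qquad\text{and the sum in \eqref{noise} is finite, with }\sigma_j\in C^\infty(\T^d).
\]
It contains the setting of \cite{PS}. The letters $u,v$ denote two solutions driven by the same noise. Initial data are deterministic unless stated otherwise. For probability measures on $L^1_0$, let $\cW(\lambda,\lambda')$ be the infimum of $\E\|X-X'\|_1$ over all couplings. It is a complete metric on the measures with a finite first moment.

\subsubsection{The first main result}

\begin{definition}\label{def}
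Let $\nu>0$ and $u_0\in L^\infty_0$. A solution of \eqref{eq} is an adapted process that almost surely satisfies the equation in the sense of distributions, starts from $u_0$, and belongs, for every $T$, to
$C([0,T];L^2_0)\cap L^2(0,T;H^1)\cap L^\infty((0,T)\times\T^d)$.
\end{definition}

\begin{proposition}\label{wp}
Let $\nu>0$. Each $u_0\in L^\infty_0$ gives a unique solution, and almost surely
\begin{equation}\label{contr}
\|u_t-v_t\|_1\le\|u_s-v_s\|_1,\qquad 0\le s\le t .
\end{equation}
The solution map extends by continuity to $L^1_0$. Inequality \eqref{contr} persists, and $(u_t)$ and $(u_t,v_t)$ are Markov processes.
\end{proposition}

We write $P_t$ for the resulting semigroup on $L^1_0$ and $P_t^*$ for its dual.

\begin{theorem}\label{main1}
Let $d\ge1$ and $\nu>0$, let $A$ be locally Lipschitz, and let $\eta$ satisfy \eqref{noise}. There are $C,\gamma>0$, depending only on $d,\nu,G,A$, with the following properties.
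\begin{itemize}
\item[(i)] For all $u_0,v_0\in L^1_0$ and $t\ge0$,
\begin{equation}\label{sync}
\E\|u_t-v_t\|_1\le Ce^{-\gamma t}\big(1+\|u_0\|_1+\|v_0\|_1\big)\|u_0-v_0\|_1 .
\end{equation}
Moreover, $e^{\gamma t/2}\|u_t-v_t\|_1\to0$ almost surely.
\item[(ii)] There is exactly one invariant probability measure $\mu_\nu$ on $L^1_0$, and
\[
\cW(P_t^*\delta_{u_0},\mu_\nu)\le Ce^{-\gamma t}(1+\|u_0\|_1)^2,\qquad u_0\in L^1_0,\ t\ge0 .
\]
\end{itemize}
\end{theorem}

The theorem rests on two propositions, proved in Sections \ref{s:pre} and \ref{s:strict}.

\begin{proposition}\label{lyap}
For $\nu>0$, $u_0\in L^\infty_0$, $t\ge0$ and $p\ge2$,
\begin{align}
\E\|u_t\|_2^2&\le e^{-2\nu t}\|u_0\|_2^2+G^2\min\{t,1/(2\nu)\},\label{L2}\\
\E\|u_t\|_p^p&\le e^{p^2G^2t}\big(1+\|u_0\|_p^p\big),\label{Lp}\\
\E\|u_1\|_2^2&\le C(d,\nu,G)\,(1+\|u_0\|_1)^2.\label{L1L2}
\end{align}
\end{proposition}

\begin{proposition}[Strict contraction]\label{strict}
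For $\nu,R>0$ there is $\theta=\theta(R,d,\nu,G,A)\in(0,1)$ such that
$\E\|u_1-v_1\|_1\le(1-\theta)\|u_0-v_0\|_1$
whenever $u_0,v_0\in L^\infty_0$ and $\|u_0\|_2+\|v_0\|_2\le R$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main1}]
(i) By \eqref{contr} we may assume that the data are bounded. Then $u_t,v_t$ are bounded at every time. We use a weighted distance, as in the weak Harris theorem \cite{HMS}. Put $w=u-v$ and $V_t=\|u_t\|_2+\|v_t\|_2$. By \eqref{L2},
\[
\E V_1\le\lambda V_0+K,\qquad \lambda=e^{-\nu},\quad K=1+2G/\sqrt{2\nu}.
\]
Take $\theta$ from Proposition \ref{strict} with $R=2K/(1-\lambda)$, and set $\beta=\theta/(2K)$ and $D_t=\|w_t\|_1(1+\beta V_t)$. Since $\|w_1\|_1\le\|w_0\|_1$ almost surely,
\[
\E D_1\le\E\|w_1\|_1+\beta(\lambda V_0+K)\|w_0\|_1 .
\]
If $V_0\le R$, the right side is at most $(1-\theta/2+\beta\lambda V_0)\|w_0\|_1\le\max\{1-\theta/2,\lambda\}D_0$. If $V_0>R$, it is at most
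\[
\Big(1+\beta\frac{1+\lambda}2V_0\Big)\|w_0\|_1\le\frac{1+\beta(1+\lambda)R/2}{1+\beta R}\,D_0 .
\]
So $\E D_1\le e^{-\gamma}D_0$ in both cases, for some $\gamma>0$. For integers $k\ge1$, the Markov property and \eqref{L1L2} give
\[
\E\|w_k\|_1\le e^{-\gamma(k-1)}\E D_1\le Ce^{-\gamma k}\big(1+\|u_0\|_1+\|v_0\|_1\big)\|w_0\|_1 .
\]
With \eqref{contr} this proves \eqref{sync}. For any data in $L^1_0$, the series $\sum_ke^{\gamma k/2}\|w_k\|_1$ now has finite expectation. This and \eqref{contr} give the almost sure statement.

(ii) By \eqref{L2}, the measures $P_s^*\delta_0$ have uniformly bounded second moments. Take $u_0=0$ in \eqref{sync} and integrate in $v_0$ against $P_s^*\delta_0$. We get $\cW(P_t^*\delta_0,P_{t+s}^*\delta_0)\le Ce^{-\gamma t}$. Hence $P_t^*\delta_0$ converges to a measure $\mu_\nu$, which obeys the same second moment bound. It is invariant, because $P_t^*$ is $1$-Lipschitz for $\cW$ by \eqref{contr}. Integrating \eqref{sync} in $v_0$ against $\mu_\nu$ gives the stated rate. In particular, $P_tF(u_0)\to\int F\dd\mu_\nu$ for every $u_0$ and every bounded Lipschitz $F$. By dominated convergence, any invariant probability measure equals $\mu_\nu$.
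\end{proof}

In the polynomial setting the convergence holds in every Sobolev space. Let $\cW_s$ be defined like $\cW$, with the $H^s$ norm in place of the $L^1$ norm.

\begin{corollary}\label{cor}
Assume the polynomial setting and $\nu>0$. For every integer $s>d/2$ we have $\mu_\nu(H^s)=1$, and there are $C,q,\gamma'>0$ such that
\[
\cW_s(P_t^*\delta_{u_0},\mu_\nu)\le Ce^{-\gamma't}(1+\|u_0\|_\infty)^q,\qquad u_0\in L^\infty_0,\ t\ge1 .
\]
If $k\in\Z^d$ is orthogonal to $c_2,\dots,c_\Bbbk$ and $\widehat\sigma_j(k)=0$ for all $j$, then $\widehat u(k)=0$ for $\mu_\nu$-almost every $u$.
\end{corollary}

The proof is in Appendix \ref{app}. The $H^\nn$-valued solutions of \cite{PS} satisfy Definition \ref{def}. So the case $s=\nn$ gives existence, uniqueness and exponential mixing on $H^\nn$ without the H\"ormander-type condition. Under the hypotheses of \cite{PS}, the last assertion applies to every $k\notin\mathcal Z_\infty$. This recovers the product form of the invariant measure found there.

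\begin{example}\label{ex}
Let $d\ge2$, $A(u)=(u^2,u^3,\dots,u^{d+1})$ and $\eta_t=W_1(t)\sin x_1+W_2(t)\cos x_1$. Then $\mathcal Z_\infty$ lies on the first coordinate axis, and the H\"ormander-type condition fails. Theorem \ref{main1} and Corollary \ref{cor} apply, also if one or both Brownian motions are removed. Theorem \ref{main1} applies as well to fluxes such as $(e^u,|u|,\sin e^{u^2})$ on $\T^3$.
\end{example}

\subsubsection{The second main result}

We now work in the polynomial setting and allow $\nu=0$. For $\nu=0$ we use the kinetic solutions of Debussche and Vovelle. The following facts hold for $C^2$ fluxes with derivatives of polynomial growth and for a class of noises containing ours; see \cite[Theorem 24 of the revised version]{DV10} and \cite[Section 2]{DV15}.
\begin{itemize}
\item Every $u_0\in L^1_0$ gives a unique kinetic solution, with continuous paths in $L^1_0$ and finite first moments.
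\item These solutions satisfy $\|u_t-v_t\|_1\le\|u_0-v_0\|_1$ almost surely and define a Markov semigroup.
\item For smooth $u_0$, the viscous solutions converge to the kinetic one in $L^1(\Omega\times(0,T)\times\T^d)$ as $\nu\to0$.
\end{itemize}

\begin{condition}[Spanning condition]\label{span}
The vectors $c_2,\dots,c_\Bbbk$ span $\R^d$.
\end{condition}

We set
\[
\kappa=\frac1{2\Bbbk+1},\qquad m=2+(2\Bbbk+1)\big(3+2(d+1)\Bbbk\big).
\]

\begin{theorem}\label{main2}
Assume the polynomial setting.
\begin{itemize}
\item[(i)] Suppose that Condition \ref{span} holds. There is $C$, depending only on $d$, $A$ and the $\sigma_j$, such that
\begin{equation}\label{unif}
\sup_{0\le\nu\le1}\ \sup_{u_0,v_0\in L^1_0}\E\|u_t-v_t\|_1\le C(\log t)^{-1/m},\qquad t\ge2 .
\end{equation}
For each $\nu\in[0,1]$, including $\nu=0$, there is exactly one invariant probability measure $\mu_\nu$ on $L^1_0$. Every probability measure $\lambda$ on $L^1_0$ satisfies $\cW(P_t^*\lambda,\mu_\nu)\le C(\log t)^{-1/m}$ for $t\ge2$. Finally, $\cW(\mu_\nu,\mu_0)\to0$ as $\nu\to0$.
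\item[(ii)] Suppose that Condition \ref{span} fails. Then for every $t>0$,
\[
\sup_{0<\nu\le1}\ \sup_{u_0\in L^\infty_0,\ \|u_0\|_\infty\le1}\cW(P_t^*\delta_{u_0},\mu_\nu)\ge\frac14 .
\]
\end{itemize}
\end{theorem}

Part (i) follows from three propositions, each of which assumes the polynomial setting and Condition \ref{span}. The first is proved in Section \ref{s:avg} and the other two in Section \ref{s:irr}. We write $\tau_hf=f(\cdot+h)$.

\begin{proposition}[Regularization by the flux]\label{avg}
There is $C=C(d,A)$ such that, for all $\nu>0$, $T>0$, $h\in\R^d$ and $u_0\in L^1_0$,
\[
\frac1T\int_T^{2T}\E\|\tau_hu_t-u_t\|_1\dd t\le C\min\big\{\Lambda,\Lambda^{1/(1+\kappa)}\big\},\qquad
\Lambda=\big(1+\|u_0\|_1+G^2T\big)\Big(\frac{|h|}T\Big)^{\kappa}.
\]
\end{proposition}

\begin{proposition}\label{down}
There is $C=C(d,A,G)$ such that $\E\|u_t\|_1\le C$ for all $\nu>0$, $t\ge1$ and $u_0\in L^1_0$. If $\eta=0$, then $\|u_t\|_1\le Ct^{-\kappa}$ for $t\ge1$.
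\end{proposition}

\begin{proposition}[Irreducibility]\label{irr}
There is $C_*\ge1$, depending only on $d$, $A$ and the $\sigma_j$, such that for all $\nu,\eps\in(0,1]$ and $u_0,v_0\in L^1_0$,
\[
\PP\big(\|u_L-v_L\|_1\le C_*\eps\big)\ge\exp(-C_*\eps^{-m}),\qquad L=3+\eps^{-1/\kappa}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main2}]
(i) First let $\nu\in(0,1]$. Put $w=u-v$ and $p=\exp(-C_*\eps^{-m})$. If $\|w_{(k+1)L}\|_1>C_*\eps$, then by \eqref{contr} the same inequality holds at the times $2L,\dots,kL$. By Proposition \ref{irr} and the Markov property, this event has conditional probability at most $(1-p)^k$ given $\mathcal F_L$. Since $\|w_{(k+1)L}\|_1\le\|w_L\|_1$, Proposition \ref{down} yields
\[
\E\|w_{(k+1)L}\|_1\le C_*\eps+Ce^{-kp}.
\]
For large $t$, define $\eps$ by $C_*\eps^{-m}=\frac12\log t$, and take $k=\lfloor t/L\rfloor-1$. Then $p=t^{-1/2}$, and $k\ge t^{3/4}$ because $L$ is at most a power of $\log t$. This proves the bound in \eqref{unif} for large $t$. Proposition \ref{down} covers the remaining $t\ge2$.

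For $\nu=0$ and smooth data, passing to the limit gives
\[
\frac1\delta\int_t^{t+\delta}\E\|w_s\|_1\dd s\le C(\log t)^{-1/m},\qquad\delta>0 .
\]
Let $\delta\to0$, using the continuity of the paths and Fatou's lemma. The $L^1$ contraction then extends the bound to all data.

By \eqref{unif}, $\cW(P_t^*\lambda,P_t^*\lambda')\le C(\log t)^{-1/m}$ for any two probability measures $\lambda,\lambda'$. As in the proof of Theorem \ref{main1}, $P_t^*\delta_0$ converges to an invariant measure $\mu_\nu$. The choice $\lambda'=\mu_\nu$ gives the rate, and hence uniqueness. Let $u^\nu$ be the solution with viscosity $\nu$ and zero initial datum. For $T\ge2$,
\[
\cW(\mu_\nu,\mu_0)\le2C(\log T)^{-1/m}+\int_T^{T+1}\E\|u^\nu_t-u^0_t\|_1\dd t .
\]
Let $\nu\to0$ and then $T\to\infty$.

(ii) Fix $t,\eps>0$. The set $\{y\in\R^d:|y\cdot c_j|<\eps\text{ for }2\le j\le\Bbbk\}$ is open, convex and symmetric. It contains a line, so its volume is infinite. By Minkowski's theorem it contains some $k\in\Z^d\setminus\{0\}$. Take $u_0=\cos(k\cdot x)$ and $v_0=0$, and let $f(s)=\E\,\widehat w_s(k)$. Then $f(0)=1/2$ and
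\[
f'(s)=-\big(\nu|k|^2+\mathrm i\,k\cdot c_1\big)f(s)-\mathrm i\sum_{j=2}^{\Bbbk}(k\cdot c_j)\,\E\int_{\T^d}(u_s^j-v_s^j)e^{-\mathrm ik\cdot x}\dd x .
\]
By \eqref{Lp}, $|f(t)|\ge\frac12e^{-\nu|k|^2t}-C_t\eps$, with $C_t$ independent of $\nu$ and $k$. A Fourier coefficient is a $1$-Lipschitz function on $L^1$, so
\[
|f(t)|\le\cW(P_t^*\delta_{u_0},\mu_\nu)+\cW(P_t^*\delta_0,\mu_\nu).
\]
Let $\nu\to0$ and then $\eps\to0$.
\end{proof}

\begin{remark}
For a polynomial flux, the non-degeneracy hypothesis of \cite{DV15} implies Condition \ref{span}, which forces $\Bbbk\ge d+1$. Among polynomial fluxes, the existence theorem of \cite{DV15} is therefore limited to $d\le2$ and $\Bbbk\le3$, and the uniqueness theorem to $d=1$ and $\Bbbk=2$. Theorem \ref{main2} covers all dimensions and degrees, including the polynomial flux of Example \ref{ex}.
\end{remark}

\begin{remark}
Under Condition \ref{span} and for fixed $\nu>0$, we may apply \eqref{sync} from time $1$ and use \eqref{contr} and Proposition \ref{down}. This gives $\E\|u_t-v_t\|_1\le C_\nu e^{-\gamma t}\|u_0-v_0\|_1$ with $C_\nu$ independent of the data.
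\end{remark}

\begin{remark}
We do not claim that the rate in \eqref{unif} is optimal, nor that it improves the rates known for $d=1$ and a convex flux. We also do not address the absolute continuity of the projections of $\mu_\nu$, which is the second main result of \cite{PS}.
\end{remark}

\subsection{Organization of this paper}

Section \ref{s:pre} contains the a priori estimates and the construction of solutions. Section \ref{s:strict} proves the strict contraction. The regularizing effect of the flux is established in Section \ref{s:avg} and is applied in Section \ref{s:irr} to obtain irreducibility. Appendix \ref{app} proves Corollary \ref{cor}.

\section{Preliminaries}\label{s:pre}

\subsection{Notation}

An integral with no indicated domain or variable is taken over $\T^d$. We write $\widehat f(k)=\int fe^{-\mathrm ik\cdot x}$, and $\|f\|_{H^s}=\|(-\Delta)^{s/2}f\|_2$ for $f$ of zero mean. The constant $C$ may change at each occurrence. From now on $\nu>0$.

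\subsection{The equation for the difference of two solutions}

The difference $w=u-v$ of two solutions satisfies
\begin{equation}\label{lin}
\partial_tw+\dv(bw)=\nu\Delta w+r
\end{equation}
with $r=0$ and $b=\one_{\{u\ne v\}}(A(u)-A(v))/(u-v)$. The field $b$ is bounded if $u$ and $v$ are bounded, or if $A$ is globally Lipschitz.

\begin{lemma}\label{l:lin}
Let $b$ be measurable with $|b|\le M$, let $r\in L^2((0,T)\times\T^d)$, and let $w\in C([0,T];L^2)\cap L^2(0,T;H^1)$ solve \eqref{lin}. Then
$\|w_T\|_1\le\|w_0\|_1+\int_0^T\|r_t\|_1\dd t$.
\end{lemma}

\begin{proof}
Let $g$ be smooth with $|g|\le1$. Choose smooth fields $b^n\to b$ almost everywhere, with $|b^n|\le M$. Let $\varphi^n$ solve
\[
\partial_t\varphi^n+b^n\cdot\nabla\varphi^n+\nu\Delta\varphi^n=0,\qquad\varphi^n_T=g .
\]
Then $|\varphi^n|\le1$ by the maximum principle, and the energy estimate bounds $\nabla\varphi^n$ in $L^2((0,T)\times\T^d)$. Testing \eqref{lin} with $\varphi^n$ gives
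\begin{equation}\label{dual}
\int w_Tg=\int w_0\varphi^n_0+\int_0^T\!\!\int r\varphi^n\dd t+\int_0^T\!\!\int w(b-b^n)\cdot\nabla\varphi^n\dd t .
\end{equation}
The last term tends to zero, since $w(b-b^n)\to0$ in $L^2$. Take the supremum over $g$.
\end{proof}

\subsection{A priori estimates of the solutions}\label{ss:apriori}

In this subsection $A$ is globally Lipschitz and $u_0\in L^\infty_0$. \emph{No constant depends on $A$.} The operator $u\mapsto\nu\Delta u-\dv A(u)$ from $H^1\cap L^2_0$ to its dual is continuous, weakly monotone, coercive and of linear growth. By \cite[Theorem 4.2.4]{LR}, equation \eqref{eq} has a unique adapted solution in $L^2(\Omega;C([0,T];L^2_0)\cap L^2(0,T;H^1))$. It satisfies \eqref{contr} by Lemma \ref{l:lin}. For $\Phi\in C^2(\R)$ with $\Phi''$ bounded, It\^o's formula \cite[Proposition A.1]{DHV} reads
\begin{equation}\label{ito}
\mathrm d\int\Phi(u)+\nu\int\Phi''(u)|\nabla u|^2\dd t=\frac12\int\Phi''(u)\Sigma\dd t+\sum_j\Big(\int\Phi'(u)\sigma_j\Big)\mathrm dW_j .
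\end{equation}
The flux does not appear, because $\Phi''(u)A(u)\cdot\nabla u$ is a divergence. The last term is a martingale. For $p\ge2$ we approximate $|y|^p$ from below by the functions $\Phi_N$ defined by
\[
\Phi_N''(y)=p(p-1)(|y|\wedge N)^{p-2},\qquad\Phi_N(0)=\Phi_N'(0)=0 .
\]
They increase with $N$ and satisfy $\Phi_N''\le p^2(1+\Phi_N)$.

\begin{lemma}\label{l:mom}
The bounds \eqref{L2}--\eqref{L1L2} hold.
\end{lemma}

\begin{proof}
The function $y(t)=\E\|u_t\|_2^2$ satisfies $y'\le-2\nu\E\|\nabla u_t\|_2^2+G^2$. Poincar\'e's inequality gives \eqref{L2}. For \eqref{Lp}, apply \eqref{ito} to $\Phi_N$, use Gronwall's lemma, and let $N\to\infty$.

Comparing $u$ with the solution started from $0$, we get $\E\|u_t\|_1^2\le2\|u_0\|_1^2+2G^2t$. Splitting the Fourier series at $|k|^2=1/\lambda$ gives
\[
\|u\|_2^2\le\lambda\|\nabla u\|_2^2+C\lambda^{-d/2}\|u\|_1^2,\qquad\lambda>0 .
\]
With $q=1+d/2$ and $\lambda=2\nu t/q$ we obtain $(t^qy)'\le C\,\E\|u_t\|_1^2+G^2$ on $(0,1]$. Integration gives \eqref{L1L2}.
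\end{proof}

The next lemma is a known form of Lenglart's inequality \cite[Chapter IV, \S4]{RY}. We include the proof because the constant matters.

\begin{lemma}\label{l:leng}
Let $X,Y\ge0$ be continuous adapted processes on $[0,T]$, with $Y$ nondecreasing and $Y_0$ deterministic. If $\E X_\tau\le\E Y_\tau$ for every stopping time $\tau\le T$, then
\[
\E\sup_{t\le T}X_t^\alpha\le\frac{\alpha^{-\alpha}}{1-\alpha}\,\E Y_T^\alpha,\qquad0<\alpha<1 .
\]
\end{lemma}

\begin{proof}
Stop when $X$ reaches $x$ or $Y$ reaches $\alpha x$. This gives
\[
\PP\big(\sup X\ge x\big)\le x^{-1}\E(Y_T\wedge\alpha x)+\PP(Y_T\ge\alpha x),
\]
an inequality that is trivial if $Y_0\ge\alpha x$. Integrate against $\alpha x^{\alpha-1}\dd x$. The two terms contribute $\frac\alpha{1-\alpha}\E(Y_T/\alpha)^\alpha$ and $\E(Y_T/\alpha)^\alpha$.
\end{proof}

\begin{lemma}\label{l:sup}
For $T\ge1$,
\begin{align}
\E\|u\|_{L^\infty((0,T)\times\T^d)}&\le C(d,\nu,G,T)\,(1+\|u_0\|_\infty),\label{sup1}\\
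\E\|u\|_{L^\infty((1/2,1)\times\T^d)}&\le C(d,\nu,G)\,(1+\|u_0\|_2).\label{sup2}
\end{align}
\end{lemma}

\begin{proof}
We prove both bounds by the iteration of \cite{DMS,DG}. For \eqref{sup1}, let $M=1\vee\|u_0\|_\infty$, $t_k=0$ and $\psi_k\equiv1$. For \eqref{sup2}, let $T=M=1$ and $t_k=\frac12-2^{-k-1}$, and let $\psi_k$ be $0$ on $[0,t_k]$, $1$ on $[t_{k+1},1]$, and affine in between. Set
\[
p_k=2(1+2/d)^k,\qquad Z_k=M\vee\|u\|_{L^{p_k}((t_k,T)\times\T^d)} .
\]
Fix $k$, and write $p=p_k$ and $\psi=\psi_k$. By \eqref{ito}, Lemma \ref{l:leng} applies to
\begin{align*}
X^N_t&=M^p+\psi(t)\int\Phi_N(u_t)+\nu\int_0^t\psi\int\Phi_N''(u)|\nabla u|^2\dd s,\\
Y_t&=M^p+\psi(0)\|u_0\|_p^p+\int_0^t\Big(\psi'\|u\|_p^p+p^2G^2\psi\,(1+\|u\|_p^p)\Big)\mathrm ds .
\end{align*}
Here $Y$ is finite by \eqref{Lp}, and $Y_T\le C^{k+1}Z_k^p$.

The Gagliardo--Nirenberg inequality $\|g\|_{2+4/d}^{2+4/d}\le C\|g\|_2^{4/d}(\|g\|_2^2+\|\nabla g\|_2^2)$ implies
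\[
\|g\|^2_{L^{2+4/d}((t_{k+1},T)\times\T^d)}\le C\Big(\sup_{t_{k+1}\le t\le T}\|g_t\|_2^2+\int_{t_{k+1}}^T\|\nabla g_t\|_2^2\dd t\Big).
\]
Take $g=|u|^{p/2}$, for which $2|\nabla g|^2\le p(p-1)|u|^{p-2}|\nabla u|^2$. We find $Z_{k+1}^p\le C\lim_N\sup_tX^N_t$. Lemma \ref{l:leng} with $\alpha=1/p$ and monotone convergence give
\[
\E Z_{k+1}\le\frac{(C^{k+1}p_k)^{1/p_k}}{1-1/p_k}\,\E Z_k .
\]
Since $p_k$ grows geometrically, the product of these factors converges. By \eqref{L2}, $\E Z_0\le M+C(1+\|u_0\|_2)$. The norm to be estimated is at most $\liminf_kZ_k$, so Fatou's lemma concludes the proof.
\end{proof}

\subsection{Well-posedness and the Markov property}

\begin{proof}[Proof of Propositions \ref{wp} and \ref{lyap}]
Uniqueness and \eqref{contr} follow pathwise from Lemma \ref{l:lin}. For existence, let $u^N$ be the solution for the Lipschitz flux $A^N(y)=A((-N)\vee y\wedge N)$, and let
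\[
\Omega_N=\big\{\|u^N\|_{L^\infty((0,T)\times\T^d)}\le N\big\}.
\]
On $\Omega_N$, the path $u^N$ solves the equation with flux $A$, and also with flux $A^{N'}$ for $N'\ge N$. Hence $u^{N'}=u^N$ on $[0,T]$ there, by Lemma \ref{l:lin}. By \eqref{sup1}, $\PP(\Omega_N)\to1$. So almost surely the sequence $u^N$ is eventually constant on each $[0,T]$, and its limit $u$ is a solution. By Fatou's lemma, the bounds of Lemmas \ref{l:mom} and \ref{l:sup} hold for $u$.

If bounded data converge in $L^1_0$, then by \eqref{contr} the solutions converge in $L^1_0$, uniformly in time, almost surely. This defines the extension, which is $1$-Lipschitz in the datum. The Markov properties follow in the usual way from pathwise uniqueness and the independence of the increments of $\eta$.
\end{proof}

Comparing $u$ with the solution restarted from $0$ at time $t$, and using \eqref{L2}, we get
\begin{equation}\label{growth}
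\E\|u_{t+s}\|_1\le\E\|u_t\|_1+G\sqrt s .
\end{equation}

In the polynomial setting with smooth $u_0$, the solution lies in $C([0,T];C^k(\T^d))$ for every $k$, almost surely. Indeed, $u$ is bounded, and
\[
u_t=e^{t\nu\Delta}u_0+\eta_t+\int_0^te^{(t-s)\nu\Delta}\big(\nu\Delta\eta_s-\dv A(u_s)\big)\dd s .
\]
The operator $e^{t\nu\Delta}\dv$ gains half a derivative in the H\"older scale with norm $O(t^{-3/4})$, so the claim follows by iteration. For such data, It\^o's formula may be applied at each point $x$.

\section{The strict contraction in $L^1$}\label{s:strict}

Let $p_*>0$ be the minimum of the kernel of $e^{T\nu\Delta}$ on $\T^d$.

\begin{lemma}\label{l:doeb}
In Lemma \ref{l:lin}, assume that $r=0$ and $\int w_0=0$. Then
\[
\|w_T\|_1\le(1-\theta_0)\|w_0\|_1,\qquad\theta_0=\tfrac14p_*^2e^{-M^2T/(2\nu)} .
\]
\end{lemma}

\begin{proof}
Take $g$ and $\varphi^n$ as in the proof of Lemma \ref{l:lin}. After changing the sign of $g$ if necessary, $\int g\ge0$. Fix $x$, let $\mathsf B$ be an auxiliary Brownian motion in $\R^d$, and put $F=1+g(x+\sqrt{2\nu}\,\mathsf B_T)$. Then $0\le F\le2$ and $\E F\ge p_*$. By Girsanov's theorem, $1+\varphi^n_0(x)=\E[ZF]$, where
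\[
Z=\exp\Big(\int_0^T\beta_t\cdot\mathrm d\mathsf B_t-\frac12\int_0^T|\beta_t|^2\dd t\Big),\qquad\beta_t=\frac{b^n(t,x+\sqrt{2\nu}\,\mathsf B_t)}{\sqrt{2\nu}} .
\]
Since $\E Z^{-1}\le e^{M^2T/(2\nu)}$, the Cauchy--Schwarz inequality gives
\[
p_*^2\le\E[ZF]\,\E[Z^{-1}F]\le2e^{M^2T/(2\nu)}\big(1+\varphi_0^n(x)\big).
\]
Thus $-1+2\theta_0\le\varphi^n_0\le1$, that is, $|\varphi^n_0-\theta_0|\le1-\theta_0$. As $w_0$ has zero mean, we may replace $\varphi_0^n$ by $\varphi_0^n-\theta_0$ in \eqref{dual}. Letting $n\to\infty$ gives $|\int w_Tg|\le(1-\theta_0)\|w_0\|_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{strict}]
By \eqref{sup2}, there is $K=C(1+R)$ such that, with probability at least $1/2$, both $|u|$ and $|v|$ are at most $K$ on $(1/2,1)\times\T^d$. On this event, the field $b$ in \eqref{lin} is bounded on that set by the Lipschitz constant $M$ of $A$ on $[-K,K]$. Apply Lemma \ref{l:doeb} on $[1/2,1]$ and \eqref{contr} on $[0,1/2]$. On the complementary event use \eqref{contr}. The claim follows with $\theta=\theta_0/2$.
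\end{proof}

\section{Proof of Proposition \ref{avg}}\label{s:avg}

By \eqref{contr} we may assume that $u_0$ is smooth. We first treat $T=1$. In Subsections \ref{ss:set}--\ref{ss:chain}, \emph{constants depend only on $d$ and on $n:=\Bbbk-1\ge1$}. In particular they are independent of $\nu$, of the noise, and of the coefficients of $A$. General $T$ will then follow by scaling.

\subsection{The dyadic bands}\label{ss:set}

Write $a(\xi)=A'(\xi)=\sum_{i=0}^n\alpha_i\xi^i$, and put $N=1+\|u_0\|_1+G^2$. Fix $R\in\{1,2,4,\dots\}$, and let
\[
I_1=(-2,2),\qquad I_R=\{R\le|\xi|<2R\}\ \text{ for }R\ge2,\qquad I''=\{\xi:\operatorname{dist}(\xi,I_R)\le R/2\}.
\]
Define the curve $\Gamma(y)=(y,y^2,\dots,y^n)$ and the linear map $B:\R^n\to\R^d$ by $Bz=\sum_{i=1}^nR^iz_i\alpha_i$. Then
\begin{equation}\label{lift}
a(\xi)=\alpha_0+B\,\Gamma(\xi/R).
\end{equation}
Let $\chi(\xi,y)=\one_{\{0<\xi<y\}}-\one_{\{y<\xi<0\}}$ and $X(\xi,t,x)=\chi(\xi,u_t(x))$. For random fields $F(t,x)$ and $F(\xi,t,x)$ respectively, set
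\[
[F]=\int_0^3\E\|F(t)\|_1\dd t,\qquad\tn F=\int_{I_R}\int_1^2\E\|F(\xi,t)\|_1\dd t\dd\xi .
\]
The main step is the following estimate on one band.

\begin{lemma}\label{l:band}
For all $z\in\R^n$, we have $\tn{\tau_{Bz}X-X}\le CN|z|^\kappa$.
\end{lemma}

Its proof uses only three bounds on the solution:
\begin{equation}\label{three}
[1+|u|]\le CN,\qquad[\one_{I''}(u)]\le CN/R,\qquad\nu\big[\one_{I''}(u)|\nabla u|^2\big]\le CRN .
\end{equation}
The first follows from \eqref{growth}. The second follows from the first, since $\one_{I''}(y)\le2(1+|y|)/R$. For the third, choose $\Phi\in C^2$ with $\Phi(0)=\Phi'(0)=0$ and $\one_{[-3R,3R]}\le\Phi''\le\one_{[-4R,4R]}$. Then $0\le\Phi(y)\le4R|y|$, and \eqref{ito} gives
$\nu[\Phi''(u)|\nabla u|^2]\le4R\|u_0\|_1+\frac32G^2$.

We also need an algebraic fact.

\begin{lemma}\label{l:lag}
There is $C_1=C_1(n)$ with the following property. If $\delta>0$, the points $y_j=y_0+j\delta$, $0\le j\le n$, lie in $[-3,3]$, and $z\in\R^n$, then there are real numbers $s_0,\dots,s_n$ with
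\[
\sum_js_j=0,\qquad\sum_js_j\Gamma(y_j)=z,\qquad|s_j|\le C_1\delta^{-n}|z| .
\]
\end{lemma}

\begin{proof}
Write the Lagrange polynomials as
$\prod_{l\ne j}\frac{y-y_l}{y_j-y_l}=\sum_{i=0}^nL_{ji}y^i$. Then $|L_{ji}|\le C\delta^{-n}$. Interpolating $y^p$ shows that $\sum_jy_j^pL_{ji}=\one_{\{p=i\}}$ for $0\le p,i\le n$. Take $s_j=\sum_{i=1}^nL_{ji}z_i$.
\end{proof}

\subsection{The estimate along one characteristic}

Fix $\delta_0=\delta_0(n)>0$ with $(n+1)\delta_0\le1/2$ and $(n+1)C_1\delta_0^{n+3}\le1$. For $0<\delta\le\delta_0$, put
\begin{equation}\label{par}
\ell=\delta^{2n+3},\qquad\eps=\delta^{n+1}R,\qquad s_*=C_1\delta^{n+3},\qquad I'=\{\xi:\operatorname{dist}(\xi,I_R)\le n\delta R\}.
\end{equation}
Note that $\delta=\ell^\kappa$.

We mollify in $x$ along the range of $B$. With $g$ the standard Gaussian density on $\R^n$, let
\[
K_\ell f=\int_{\R^n}\tau_{\ell Bz}f\;g(z)\dd z .
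\]
This operator is a contraction on every $L^p$ and commutes with translations. For smooth $q:\T^d\to\R^n$, integration by parts in $z$ gives
\begin{equation}\label{Kdiv}
K_\ell\dv(Bq)=\frac1\ell\int_{\R^n}z\cdot\tau_{\ell Bz}q\;g(z)\dd z,\qquad\text{so}\qquad\|K_\ell\dv(Bq)\|_1\le\frac C\ell\|q\|_1 .
\end{equation}

To mollify in $\xi$, fix a smooth probability density $\phi$ supported in $[-1,1]$, and let $\phi_\eps=\eps^{-1}\phi(\cdot/\eps)$. Set
\[
S_\xi(y)=\int_0^y\phi_\eps(\zeta-\xi)\dd\zeta=\int_\R\phi_\eps(\zeta)\chi(\xi+\zeta,y)\dd\zeta .
\]
Primes on $S_\xi$ denote derivatives in $y$. Since $n\delta R+\eps\le R/2$, we have
\begin{equation}\label{S}
\begin{gathered}
\int_{I'}|S_\xi(y)|\dd\xi\le|y|,\qquad\int_{I'}S'_\xi(y)\dd\xi\le\one_{I''}(y),\\
\int_{I'}\big(|S''_\xi(y)|+S_\xi'(y)^2\big)\dd\xi\le\frac C\eps\one_{I''}(y).
\end{gathered}
\end{equation}

\begin{lemma}\label{l:char}
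There is a function $e:I'\to[0,\infty)$ with $\int_{I'}e(\xi)\dd\xi\le CN\delta$ such that
\[
\int_J\E\big\|\tau_{sa(\xi)}K_\ell S_\xi(u_{t+s})-K_\ell S_\xi(u_t)\big\|_1\dd t\le e(\xi)
\]
whenever $\xi\in I'$, $|s|\le s_*$, and the intervals $J$ and $J+s$ lie in $[0,3]$.
\end{lemma}

\begin{proof}
The case $s<0$ reduces to the case $s>0$ by a translation in $t$ and $x$. So let $s>0$. By It\^o's formula and \eqref{lift}, the field $Y=S_\xi(u)$ satisfies
\[
\mathrm dY+a(\xi)\cdot\nabla Y\dd t=\big(\nu\Delta Y-\dv(Bq)+H\big)\dd t+\sum_jS'_\xi(u)\sigma_j\dd W_j,
\]
where
\[
q=\int_0^uS_\xi'(\zeta)\big(\Gamma(\zeta/R)-\Gamma(\xi/R)\big)\dd\zeta,\qquad H=S''_\xi(u)\big(\tfrac12\Sigma-\nu|\nabla u|^2\big).
\]
The function $S_\xi'$ is nonnegative and is supported where $|\zeta-\xi|\le\eps$, inside $[-3R,3R]$. Therefore $|q|\le C(\eps/R)|S_\xi(u)|$.

Let $U_r=e^{(s-r)\nu\Delta}\tau_{ra(\xi)}$, a contraction on every $L^p$. Duhamel's formula gives
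\begin{align*}
\tau_{sa(\xi)}K_\ell Y_{t+s}-K_\ell Y_t={}&K_\ell(e^{s\nu\Delta}-1)Y_t+\int_0^sU_rK_\ell\big(H-\dv(Bq)\big)_{t+r}\dd r\\
&+\sum_j\int_0^sU_rK_\ell\big(S_\xi'(u_{t+r})\sigma_j\big)\dd_rW_j(t+r).
\end{align*}
For the first term we use $\|(e^{s\nu\Delta}-1)Y\|_1\le\sqrt{2d\nu s}\,\|\nabla Y\|_1$. For the second we use \eqref{Kdiv}. By It\^o's isometry, the expected square of the $L^2$ norm of the third is at most $G^2\int_0^s\E\|S_\xi'(u_{t+r})\|_2^2\dd r$. Integrating over $J$, we obtain the asserted inequality with
\[
e(\xi)=C\Big(\sqrt{\nu s_*}\,\big[S_\xi'(u)|\nabla u|\big]+\frac{s_*\eps}{\ell R}\big[S_\xi(u)\big]+s_*\big[S''_\xi(u)(G^2+\nu|\nabla u|^2)\big]+G\sqrt{s_*}\,\big[S_\xi'(u)^2\big]^{1/2}\Big).
\]

Now integrate over $I'$, using \eqref{S} and \eqref{three}. For the first term, the Cauchy--Schwarz inequality gives
\[
\sqrt\nu\,\big[\one_{I''}(u)|\nabla u|\big]\le C\sqrt{RN}\sqrt{N/R}=CN .
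\]
For the last term, apply the Cauchy--Schwarz inequality in $\xi$, with $|I'|\le6R$. Since $G^2\le N$ and $G\le N$, we arrive at
\[
\int_{I'}e(\xi)\dd\xi\le CN\Big(\sqrt{s_*}+\frac{s_*\eps}{\ell R}+\frac{s_*R}\eps+\sqrt{\frac{s_*R}\eps}\Big).
\]
By \eqref{par}, the four terms in parentheses are of order $\delta^{(n+3)/2}$, $\delta$, $\delta^2$ and $\delta$.
\end{proof}

\subsection{The chain of characteristics}\label{ss:chain}

\begin{proof}[Proof of Lemma \ref{l:band}]
\textbf{Step 1: the mollified field.} Let $|z|\le\ell$ and $\xi\in I_R$, and put $\xi_j=\xi+j\delta R\in I'$ for $0\le j\le n$. Apply Lemma \ref{l:lag} to $y_j=\xi_j/R$. By \eqref{lift} and \eqref{par}, the resulting numbers satisfy
\[
\sum_js_j=0,\qquad\sum_js_ja(\xi_j)=Bz,\qquad|s_j|\le s_* .
\]
Thus the $n+1$ displacements $(s_j,s_ja(\xi_j))$ lead from $(t,x)$ to $(t,x+Bz)$. If $t\in[1,2]$, all intermediate times lie in $[0,3]$, because $(n+1)s_*\le1$. On the $j$-th segment, replace $\chi(\xi,u)$ by $S_{\xi_j}(u)$ at both ends and use Lemma \ref{l:char}. The triangle inequality gives
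\begin{equation}\label{chain}
\int_1^2\E\|(\tau_{Bz}-1)K_\ell X(\xi,t)\|_1\dd t\le\sum_{j=0}^n\Big(e(\xi_j)+2\big[S_{\xi_j}(u)-\chi(\xi,u)\big]\Big).
\end{equation}

The quantity $S_{\xi_j}(y)$ is an average of $\chi(\xi+\zeta,y)$ over $|\zeta|\le(n+1)\delta R\le R/2$. For such $\zeta$,
\[
\int_{I_R}|\chi(\xi+\zeta,y)-\chi(\xi,y)|\dd\xi\le C\delta(1+|y|).
\]
Indeed, the left side is always at most $2|\zeta|$, and it vanishes if $R\ge2$ and $|y|<R/2$. Integrating \eqref{chain} over $I_R$ and using \eqref{three}, we get $\tn{(\tau_{Bz}-1)K_\ell X}\le CN\ell^\kappa$.

A longer translation is a sum of at most $1+|z|/\ell$ translations of this kind. Hence, with $\ell_0=\delta_0^{2n+3}$,
\begin{equation}\label{moll}
\tn{(\tau_{Bz}-1)K_\ell X}\le CN\ell^\kappa\big(1+|z|/\ell\big),\qquad z\in\R^n,\quad0<\ell\le\ell_0 .
\end{equation}

\textbf{Step 2: removal of the mollifier.} Since $g$ is Gaussian, $K_\ell=K_{\sqrt3\ell/2}K_{\ell/2}$. Averaging \eqref{moll} at scale $\ell/2$ over Gaussian translations of size $\sqrt3\ell/2$, we find
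\[
\tn{K_\ell X-K_{\ell/2}X}\le CN\ell^\kappa .
\]
By dominated convergence, $\tn{K_\ell X-X}\to0$ as $\ell\to0$. Summing over the scales $2^{-i}\ell$ therefore gives $\tn{K_\ell X-X}\le CN\ell^\kappa$. Together with \eqref{moll} for $\ell=|z|$, this proves the lemma for $0<|z|\le\ell_0$. For $|z|>\ell_0$ it follows from $\tn X\le[u]\le CN$.
\end{proof}

\subsection{Summation over the bands}

\begin{proof}[Proof of Proposition \ref{avg}]
The process $t\mapsto u_{Tt}$ solves \eqref{eq} with flux $TA$, viscosity $T\nu$ and noise coefficients $\sqrt T\sigma_j$. Apply Lemma \ref{l:band} to it. Now
\[
N=1+\|u_0\|_1+G^2T,\qquad Bz=T\sum_{i=1}^nR^iz_i(i+1)c_{i+1}.
\]
By Condition \ref{span}, we can write $h=\sum_{i=1}^nh_i(i+1)c_{i+1}$ with $|h_i|\le C(A)|h|$. The choice $z_i=h_i/(TR^i)$ gives $Bz=h$ and $|z|\le C|h|/(TR)$. Therefore
\[
\frac1T\int_T^{2T}\!\!\int_{I_R}\E\|\tau_h\chi(\xi,u_t)-\chi(\xi,u_t)\|_1\dd\xi\dd t\le C\min\{\Lambda R^{-\kappa},R\},
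\]
where the second bound comes from $|I_R|\le4R$. The bands $I_R$ partition $\R$, and $\int_\R|\chi(\xi,y)-\chi(\xi,y')|\dd\xi=|y-y'|$. It remains to sum over $R=1,2,4,\dots$. The sum is always at most $C\Lambda$. If $\Lambda\ge1$, splitting it at $R=\Lambda^{1/(1+\kappa)}$ gives the bound $C\Lambda^{1/(1+\kappa)}$.
\end{proof}

\section{Proof of Irreducibility}\label{s:irr}

In this section, constants depend on $d$, $A$ and the noise, but not on $\nu$ or the initial data.

\subsection{Bounds independent of the initial datum}

\begin{proof}[Proof of Proposition \ref{down}]
If $f$ has zero mean, then $\|f\|_1$ is at most the average of $\|\tau_hf-f\|_1$ over $h\in[-\pi,\pi]^d$. So Proposition \ref{avg} gives
\begin{equation}\label{mean}
\frac1T\int_T^{2T}\E\|u_t\|_1\dd t\le C\min\{\Lambda_T,\Lambda_T^\vartheta\},\qquad\Lambda_T=\frac{1+\|u_0\|_1+G^2T}{T^\kappa},\quad\vartheta=\frac1{1+\kappa}.
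\end{equation}
By \eqref{growth}, $\E\|u_{2T}\|_1$ exceeds the left side by at most $G\sqrt T$. Put $y(t)=1+\E\|u_t\|_1$. Taking $T=s/2$ and using the Markov property and Jensen's inequality, we get a constant $C_2\ge1$ with
\[
y(t+s)\le C_2\big(y(t)s^{-\kappa}\big)^\vartheta,\qquad t\ge0,\quad0<s\le1 .
\]
The choice $t=s=2^{-k-1}$ yields
\[
\log y(2^{-k})\le\log C_2+(k+1)\log2+\vartheta\log y(2^{-k-1}).
\]
We iterate this inequality. Since $y$ is bounded on $[0,1]$ by \eqref{growth}, and $\vartheta<1$, we conclude that
\[
\log y(1)\le\sum_{k\ge0}\vartheta^k\big(\log C_2+(k+1)\log2\big).
\]
This bound does not depend on $u_0$, so by the Markov property it holds at all times $t\ge1$.

If $\eta=0$, then $\|u_t\|_1$ is nonincreasing by \eqref{contr}. Applying \eqref{mean} from time $1$ gives $\|u_{1+2T}\|_1\le CT^{-\kappa}$, and the second claim follows.
\end{proof}

\subsection{The small-noise argument}

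\begin{proof}[Proof of Proposition \ref{irr}]
We may assume that $u_0$ and $v_0$ are smooth, since approximating each of them within $\eps$ only adds $2$ to $C_*$. Set
\[
\ell=\eps^{1/\kappa},\qquad T=1/\ell,\qquad\beta=\eps\,\ell^{1+(d+1)\Bbbk},\qquad\text{so that}\quad T/\beta^2=\eps^{-m}.
\]
Let $\rho_\ell$ be a standard mollifier supported in the ball of radius $\ell$. Apply Proposition \ref{avg} from time $1$, with unit time scale, and use Proposition \ref{down}. We obtain
\[
\int_2^3\E\big(\|u_t-\rho_\ell*u_t\|_1+\|v_t-\rho_\ell*v_t\|_1\big)\dd t\le C\ell^\kappa=C\eps .
\]
By Markov's inequality, there are a deterministic time $t_*\in[2,3]$ and a constant $C_3$ such that the event
\[
E=\big\{\|u_{t_*}\|_1+\|v_{t_*}\|_1\le C_3,\quad\|u_{t_*}-\rho_\ell*u_{t_*}\|_1+\|v_{t_*}-\rho_\ell*v_{t_*}\|_1\le C_3\eps\big\}
\]
has probability at least $1/2$.

Let $\zeta_t=\eta_{t_*+t}-\eta_{t_*}$ and $F=\{\sup_{t\le T}\|\zeta_t\|_{C^2}\le\beta\}$. This event is independent of $E$. A real Brownian motion stays in $[-r,r]$ up to time $T$ with probability at least $c\exp(-\pi^2T/(8r^2))$, where $c>0$ is universal. The noise has finitely many smooth components, so $\PP(E\cap F)\ge\exp(-C\eps^{-m})$.

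We now work on $E\cap F$. Let $\bar u$ be the solution of the unforced equation with $\bar u_0=\rho_\ell*u_{t_*}$. Then $\|\bar u_0\|_{C^1}\le K:=C\ell^{-d-1}$, where we take $K\ge1$. The maximum principle gives $\|\bar u_t\|_\infty\le K$. Applying \eqref{contr} to $\bar u$ and its translates gives $\|\nabla\bar u_t\|_1\le dK$. By Proposition \ref{down}, $\|\bar u_T\|_1\le CT^{-\kappa}=C\eps$.

The function $w_t=u_{t_*+t}-\bar u_t-\zeta_t$ solves \eqref{lin} with a bounded field $b$ and with
\[
r=\nu\Delta\zeta-\big(A'(\bar u+\zeta)-A'(\bar u)\big)\cdot\nabla\bar u-A'(\bar u+\zeta)\cdot\nabla\zeta .
\]
Since $\nu,\beta\le1$, we have $\|r_t\|_1\le CK^\Bbbk\beta$. The estimate in Lemma \ref{l:lin} does not depend on the size of $b$, and it gives
\[
\|u_{t_*+T}\|_1\le\|\bar u_T\|_1+\|\zeta_T\|_1+\|w_0\|_1+CTK^\Bbbk\beta\le C\eps .
\]
The same bound holds for $v$. As $t_*+T\le L$, \eqref{contr} shows that $\|u_L-v_L\|_1\le C\eps$ on $E\cap F$.
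\end{proof}

\appendix
\section{Proof of Corollary \ref{cor}}\label{app}

Here constants may depend on $\nu$. We first assume that $u_0$ is smooth.

\textbf{Step 1: $L^p$ bounds.} Let $p\ge2$ be even and $U=|u|^{p/2}\operatorname{sgn}u$. Since $u$ has zero mean,
\[
\|u\|_p^p\le\iint|u(x)-u(y)|^p\dd x\dd y\le C\iint|U(x)-U(y)|^2\dd x\dd y\le C\|\nabla U\|_2^2 .
\]
In It\^o's formula for $\|u\|_p^p$, the stochastic integral is a martingale by \eqref{Lp}. With Young's inequality we get $\frac{\mathrm d}{\mathrm dt}\E\|u_t\|_p^p\le-c\,\E\|u_t\|_p^p+C$ for some $c>0$. Thus
\begin{equation}\label{Lpunif}
\sup_{t\ge0}\E\|u_t\|_p^p\le\|u_0\|_p^p+C .
\end{equation}

\textbf{Step 2: $H^s$ bounds.} The standard product and Gagliardo--Nirenberg inequalities give
\begin{gather*}
\|\dv A(u)\|_{H^{s-1}}\le C(1+\|u\|_\infty)^\Bbbk\|u\|_{H^s},\qquad\|u\|_{H^s}\le\|u\|_{H^{s+1}}^{s/(s+1)}\|u\|_2^{1/(s+1)},\\
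\|u\|_\infty\le C\|u\|_{H^{s+1}}^{\omega}\|u\|_{p_0}^{1-\omega},\qquad\omega=\frac{d/p_0}{s+1-d/2+d/p_0}.
\end{gather*}
Choose $p_0\ge2$ so large that $\Bbbk\omega<1/(s+1)$. By Young's inequality there is an even $p\ge p_0$ with
\[
2\|u\|_{H^{s+1}}\|\dv A(u)\|_{H^{s-1}}\le\nu\|u\|^2_{H^{s+1}}+C(1+\|u\|_p^p).
\]
In It\^o's formula for $\|u\|_{H^s}^2$, the stochastic integrands $2\int u\,(-\Delta)^s\sigma_j$ are square integrable by \eqref{L2}. So $y(t)=\E\|u_t\|_{H^s}^2$ is finite, and by \eqref{Lpunif},
\[
y'\le-\nu\,\E\|u_t\|_{H^{s+1}}^2+CM,\qquad M=1+\|u_0\|_p^p .
\]
Use $\|u\|_{H^s}^2\le\lambda\|u\|_{H^{s+1}}^2+\lambda^{-s}\|u\|_2^2$ with $\lambda=\nu t/(s+1)$. It gives $(t^{s+1}y)'\le CM$ on $(0,1]$, so $y(1)\le CM$. The Markov property and \eqref{Lpunif} then yield
\begin{equation}\label{Hs}
\sup_{t\ge1}\E\|u_t\|_{H^s}^2\le C(1+\|u_0\|_p^p).
\end{equation}
The $H^s$ norm is lower semicontinuous on $L^1_0$. Hence \eqref{Hs} extends to bounded $u_0$ by mollification, and $\int\|u\|_{H^s}^2\,\mu_\nu(\mathrm du)<\infty$. These conclusions hold for every integer $s>d/2$.

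\textbf{Step 3: conclusion.} Let $v$ be a solution whose initial datum has law $\mu_\nu$ and is independent of the noise, and let $w=u-v$. Splitting the Fourier series gives
\[
\|w\|_{H^s}\le C\|w\|_1^{\omega'}\|w\|_{H^{s+1}}^{1-\omega'},\qquad\omega'=\frac1{s+1+d/2}.
\]
Take expectations and apply H\"older's inequality. Then use \eqref{sync}, and Step 2 with $s+1$ in place of $s$. This proves the bound on $\cW_s$ with $\gamma'=\omega'\gamma$.

Finally, for $k$ as in the corollary, $\frac{\mathrm d}{\mathrm dt}\widehat u_t(k)=-(\nu|k|^2+\mathrm i\,k\cdot c_1)\widehat u_t(k)$. So the closed set $\{\widehat u(k)=0\}$ has full measure under every $P_t^*\delta_0$, and hence under $\mu_\nu$. \qed

\end{document}
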